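\documentclass[12pt]{amsart}
\usepackage{mathrsfs, amssymb, amsmath, amsthm, array}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{{\mathsf{k}}}
\newcommand{\bkk}{{\bar{\mathsf{k}}}}
\newcommand{\Gal}{{\mathbf{G}}}
\newcommand{\cO}{{\mathscr{O}}}
\newcommand{\cA}{{\mathscr{A}}}
\newcommand{\cE}{{\mathscr{E}}}
\newcommand{\cH}{{\mathscr{H}}}
\newcommand{\cK}{{\mathscr{K}}}
\newcommand{\cL}{{\mathscr{L}}}
\newcommand{\cM}{{\mathscr{M}}}
\newcommand{\cR}{{\mathscr{R}}}
\newcommand{\cT}{{\mathscr{T}}}
\newcommand{\cU}{{\mathscr{U}}}
\newcommand{\cV}{{\mathscr{V}}}
\newcommand{\cW}{{\mathscr{W}}}
\newcommand{\Db}{\mathrm{D}^{\mathrm{b}}}
\newcommand{\rA}{\mathrm{A}}
\newcommand{\rK}{\mathrm{K}}
\newcommand{\rN}{\mathrm{N}}
\newcommand{\rP}{\mathrm{P}}
\newcommand{\larrow}{\longrightarrow}

\DeclareMathOperator{\Br}{Br}
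\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}

\renewcommand\labelenumi{\rm (\roman{enumi})}
\renewcommand\theenumi{\rm (\roman{enumi})}
\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Zero-cycles on prime Fano threefolds over number fields}
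\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the local-global conjecture of Colliot-Th\'el\`ene, Sansuc, Kato, and Saito
for zero-cycles on prime Fano threefolds of genus~7, 9, 10, and~12 over an arbitrary number field.
Finiteness of Tate--Shafarevich groups is not assumed.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{The main result}

In this paper we compare zero-cycles on a Fano threefold over a number field~$\kk$
with zero-cycles over the completions~$\kk_v$.
For a smooth projective geometrically connected $\kk$-variety~$X$ we set $X_v := X_{\kk_v}$,
denote by $\rA_0(X) \subset \CH_0(X)$ the subgroup of classes of degree~0,
and by~$I(X)$ the least positive degree of a zero-cycle on~$X$.

The expected relation between the global and the local groups was formulated by
Colliot-Th\'el\`ene and Sansuc~\cite{CTS81}, Kato and Saito~\cite{KS86}, and Colliot-Th\'el\`ene~\cite{CT95}.
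We recall it in the form given in~\cite{W12,HW16}.
Let $M_v := \CH_0(X_v)$ if~$v$ is finite,
and let~$M_v$ be the quotient of~$\CH_0(X_v)$ by the norms from the algebraic closure of~$\kk_v$ if~$v$ is archimedean.
For an abelian group~$M$ set $M^\wedge := \varprojlim M/nM$.
Then {\sf Conjecture~(E)} asserts that the Brauer--Manin pairing gives an exact sequence
\begin{equation}
\label{eq:e}
\CH_0(X)^\wedge \larrow \Big(\prod\nolimits_v M_v\Big)^\wedge \larrow \Hom(\Br(X),\QQ/\ZZ).
\end{equation}

The conjecture holds for smooth compactifications of homogeneous spaces of connected linear groups
with connected stabilizers~\cite{Liang13}, and for fibrations in such varieties over a projective space~\cite{HW16}.
For fibrations over a curve of positive genus the known theorems assume that the Tate--Shafarevich group of the Jacobian is finite,
or at least has no divisible part, see~\cite{CT00,Fr03,W12,HW16}.
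Much less is known for varieties that come with neither a group action nor a fibration;
see~\cite[\S4]{CT22} for a discussion of the problem.

We consider {\sf prime Fano threefolds}, i.e., smooth Fano threefolds~$X$
whose geometric Picard group is generated by the canonical class.
The genus~$g$ of~$X$ is defined by $(-K_X)^3 = 2g - 2$.
Our result covers the four families whose members are all geometrically rational:
\begin{itemize}
\item $X_{12}$, of genus~7, forms of linear sections of the spinor tenfold;
\item $X_{16}$, of genus~9, forms of linear sections of the Lagrangian Grassmannian $\mathrm{LGr}(3,6)$;
\item $X_{18}$, of genus~10, forms of linear sections of the adjoint variety of type~$\mathrm{G}_2$;
\item $X_{22}$, of genus~12.
\end{itemize}

\begin{theorem}
\label{theorem:main}
Let $X$ be a prime Fano threefold of genus $g \in \{7,9,10,12\}$ over a number field~$\kk$.
\begin{enumerate}
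\item
\label{main:ch0}
The map $\CH_0(X) \to \prod_v \CH_0(X_v)$ is injective,
and its image consists of all families~$(z_v)$ such that $\deg(z_v)$ does not depend on~$v$.
\item
\label{main:index}
We have $\rA_0(X) \cong \bigoplus_v \rA_0(X_v)$, and $I(X)$ is the least common multiple of the integers~$I(X_v)$.
In particular, zero-cycles of degree~$1$ on~$X$ satisfy the Hasse principle.
\item
\label{main:e}
Conjecture~\textup{(E)} holds for~$X$.
\end{enumerate}
\end{theorem}

The theorem applies to every smooth member of these families, and~$X$ is not required to have a point or a curve of small degree.
For $g = 7$, $9$, $10$ the intermediate Jacobian of~$X$ is an abelian variety of dimension~$7$, $3$, $2$,
but no hypothesis on its Tate--Shafarevich group is needed.

In genus~7 the conditions at the finite places turn out to be empty.
Together with the rationality criterion of Kuznetsov and Prokhorov~\cite{KP} this gives the following.

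\begin{corollary}
\label{corollary:main}
Let $X$ be a prime Fano threefold of genus~$7$ over a number field~$\kk$.
The following conditions are equivalent:
\begin{enumerate}
\item $X(\kk_v) \ne \varnothing$ for every real place~$v$;
\item $X$ has a zero-cycle of degree~$1$;
\item $X$ becomes rational over an extension of~$\kk$ of odd degree.
\end{enumerate}
In particular, they all hold if~$\kk$ is totally imaginary.
\end{corollary}

These results concern zero-cycles only; we do not prove the Hasse principle for rational points.
Nor do we settle the case of intersections of two quadrics in~$\PP^5$, see Remark~\ref{remark:v4}.

\subsection{From cycles to sheaves}

The proof does not construct points on~$X$ directly.
We construct a class in the Grothendieck group~$\rK_0(X)$ and then show that it comes from a zero-cycle.

Let $\rP(X) \subset \rK_0(X)$ be the group of classes that over~$\bkk$ become multiples of the class of a point.
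In Section~\ref{section:k-theory} we establish, over any field of characteristic zero, an exact sequence
\begin{equation*}
0 \larrow \CH_0(X) \larrow \rP(X) \larrow H^3(\kk,\QQ/\ZZ(2)) \larrow H^3(\kk(X),\QQ/\ZZ(2)).
\end{equation*}
It is obtained by the method of Bloch~\cite{Bloch81} and Colliot-Th\'el\`ene--Raskind~\cite{CTR85}
from a theorem of Kahn~\cite{Kahn93}.
Over a number field the third term is detected by the real places,
so it is enough to prove a local-global principle for~$\rP(X)$.

The advantage of~$\rP(X)$ is that it can be computed, with integral coefficients,
from a semiorthogonal decomposition of the derived category~$\Db(X)$.
For cycles of codimension~2 over a closed field an integral comparison of this kind is proved in~\cite[\S8.2]{KP},
and over non-closed fields such cycles are studied by means of~$\rK_0$ in~\cite{BW}.
The decompositions we need were constructed by Kuznetsov~\cite{K06,K22}.
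Their components are twisted derived categories of points and, for $g \ne 12$,
the derived category of a curve~$\Gamma$ twisted by a Brauer class~$\alpha$.

\subsection{Twisted curves}

This reduces the problem to a question about $\alpha$-twisted sheaves on~$\Gamma$, which we answer in Section~\ref{section:curves}.
We look for a class in $\rK_0(\Gamma,\alpha)$ with prescribed localizations.
Its determinant is known in advance over~$\bkk$, because all points of~$X_\bkk$ have the same class.
This is why the Tate--Shafarevich group does not appear.

For classes of rank~0 the required statement is Theorem~\ref{theorem:curves}.
It is a version, with a fixed divisor class, of results on Severi--Brauer fibrations over curves
due to Salberger~\cite{Sal88}, Colliot-Th\'el\`ene~\cite{CT00}, and Frossard~\cite{Fr03}.
We give a direct proof: each local class is represented by the determinant of a morphism of twisted bundles,
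such determinants fill an open subset of a linear system, and weak approximation applies.

To reduce to rank~0 one needs a global twisted sheaf of the right rank.
This is a period-index problem, and it is the only place where the particular geometry of~$X$ matters.
In Section~\ref{section:general} we prove a general result (Theorem~\ref{theorem:general})
under the assumption that the index of~$\alpha$ is squarefree.
In Section~\ref{section:fano} we check that for our threefolds this index divides~6.

\section{Preliminaries}
\label{section:preliminaries}

All fields have characteristic zero.
We write~$\Gal$ for the absolute Galois group of the base field~$\kk$,
and for a field extension~$F/\kk$ we fix an embedding $\bkk \subset \bar{F}$.
A {\sf curve} is always smooth, projective, and geometrically connected.

\subsection{Standard results}

For a smooth projective geometrically connected variety~$Y$ there is an exact sequence
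\begin{equation}
\label{eq:hs}
0 \larrow \Pic(Y) \larrow \Pic(Y_\bkk)^\Gal \xrightarrow{\ \partial\ } \Br(\kk) \larrow \Br(\kk(Y)),
\end{equation}
compatible with extensions of the base field.
Recall also that the period of a Brauer class of a field divides its index, and that the two have the same prime divisors.
So they coincide if the index is squarefree.

\begin{theorem}[{\cite[Theorem~12.2]{MS82}}]
\label{theorem:ms}
Let $A$ be a central division algebra of squarefree degree~$r$ over a field~$F$.
An element $f \in F^\times$ is a reduced norm from~$A$ if and only if $(f) \cup [A] = 0$ in $H^3(F,\mu_r^{\otimes 2})$.
\end{theorem}

The ``only if'' part is elementary and holds for every central simple algebra whose class is killed by~$r$.
The arithmetic facts that we use are collected in the next statement.

\begin{theorem}
\label{theorem:arithmetic}
Let $\kk$ be a number field and let $\Gamma$ be a curve over~$\kk$.
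\begin{enumerate}
\item
\label{ar:br}
The sequence $0 \to \Br(\kk) \to \bigoplus_v \Br(\kk_v) \to \QQ/\ZZ \to 0$ is exact,
and the index of a class in~$\Br(\kk)$ is the least common multiple of its local indices.
\item
\label{ar:h3}
The map $H^3(\kk,\QQ/\ZZ(2)) \to \prod_v H^3(\kk_v,\QQ/\ZZ(2))$ is injective,
and the factors at the non-real places vanish.
\item
\label{ar:kato}
For any $r \ge 1$ the map $H^3(\kk(\Gamma),\mu_r^{\otimes 2}) \to \prod_v H^3(\kk_v(\Gamma),\mu_r^{\otimes 2})$ is injective.
\item
\label{ar:good}
The image of a class $\alpha \in \Br(\Gamma)$ in $\Br(\Gamma_v)$ is zero for all but finitely many~$v$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part~\ref{ar:br} is the Albert--Brauer--Hasse--Noether theorem.
Part~\ref{ar:h3} is due to Tate, see~\cite[Ch.~I, Theorem~4.10]{Milne}, and part~\ref{ar:kato} is~\cite[Theorem~0.8]{Kato86}.
For~\ref{ar:good} note that for almost all~$v$ the class~$\alpha$ extends to a smooth projective model of~$\Gamma_v$
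over the ring of integers of~$\kk_v$, and the Brauer group of such a model vanishes by~\cite[\S\S2--3]{Gr68}.
\end{proof}

\subsection{Twisted sheaves on curves}

For a smooth projective variety~$Y$ and $\alpha \in \Br(Y)$ we denote by~$\Db(Y,\alpha)$ and~$\rK_0(Y,\alpha)$
the bounded derived category and the Grothendieck group of $\alpha$-twisted coherent sheaves.
Every element of~$\rK_0(Y,\alpha)$ is a difference of classes of twisted vector bundles.
We keep the notation~$\alpha$ after an extension of scalars.
If $Y = \Spec(\kk)$, the rank gives an isomorphism
\begin{equation}
\label{eq:k0-point}
\rK_0(\Spec(\kk),\alpha) \cong \ind(\alpha) \cdot \ZZ.
\end{equation}

Now let $Y = \Gamma$ be a curve.
We write $\ind(\alpha)$ for the index of~$\alpha$ at the generic point,
and~$A$ for the corresponding division algebra over~$\kk(\Gamma)$.
The rank of any twisted sheaf is a multiple of~$\ind(\alpha)$.
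There is a twisted vector bundle of rank exactly~$\ind(\alpha)$:
extend a twisted sheaf of this rank from the generic point and divide by the torsion.
For a closed point~$y \in \Gamma$ we denote by $\alpha(y) \in \Br(\kk(y))$ the value of~$\alpha$ at~$y$.

\begin{definition}
Let $\Div(\Gamma,\alpha)$ be the group of divisors $\sum m_y y$ on~$\Gamma$ such that $\ind(\alpha(y))$ divides~$m_y$ for all~$y$.
The {\sf twisted divisor class group} is
\begin{equation*}
\Pic(\Gamma,\alpha) := \Div(\Gamma,\alpha)/\{ \ddiv(\Nrd(a)) \mid a \in A^\times \}.
\end{equation*}
\end{definition}

For a torsion twisted sheaf~$\cT$ let $\ddiv(\cT)$ be the divisor
whose multiplicity at~$y$ is the length of~$\cT_\bkk$ at a point of~$\Gamma_\bkk$ over~$y$.
The following lemma is well known.
Its proof also shows that divisors of reduced norms do lie in~$\Div(\Gamma,\alpha)$.

\begin{lemma}
\label{lemma:k0-curve}
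The map $\cT \mapsto \ddiv(\cT)$ identifies the kernel of $\rk \colon \rK_0(\Gamma,\alpha) \to \ZZ$ with~$\Pic(\Gamma,\alpha)$,
compatibly with extensions of the base field.
\end{lemma}

\begin{proof}
Twisted sheaves are the same as modules over an Azumaya algebra~$\cA$ with generic fiber~$A$.
The localization sequence~\cite[\S5]{Quillen} reads
\begin{equation*}
\rK_1(A) \larrow \bigoplus\nolimits_y \rK_0(\Spec(\kk(y)),\alpha(y)) \larrow \rK_0(\Gamma,\alpha) \larrow \rK_0(A) \larrow 0.
\end{equation*}
By~\eqref{eq:k0-point} the last map is the rank and the second term is~$\Div(\Gamma,\alpha)$.
The group~$\rK_1(A)$ is a quotient of~$A^\times$.
If $a \in A^\times$ is regular at~$y$, the component at~$y$ of its image is the class of the cokernel of~$a$ on~$\cA$.
\'Etale locally~$\cA$ is a matrix algebra, and the length of the corresponding twisted sheaf
is the order of vanishing of $\det(a) = \Nrd(a)$.
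Every element of~$A^\times$ is a ratio of two such elements, so the first map is $\ddiv \circ \Nrd$.
Compatibility with field extensions follows from the equality $\ddiv(\cT_F) = \ddiv(\cT)_F$.
\end{proof}

If $\alpha = 0$, for instance over~$\bkk$, we have $\Pic(\Gamma,\alpha) = \Pic(\Gamma)$.
For $\delta \in \Pic(\Gamma_\bkk)^\Gal$ and a field extension~$F/\kk$ we denote by
\begin{equation*}
\Pic_\delta(\Gamma_F,\alpha) \subset \Pic(\Gamma_F,\alpha)
\end{equation*}
the (possibly empty) set of elements whose image in~$\Pic(\Gamma_{\bar{F}})$ is~$\delta$.
Elements of the group~$\Pic_0(\Gamma_F,\alpha)$ are represented by principal divisors.
Since $f^{\ind(\alpha)}$ is a reduced norm for every function~$f$, this group is killed by~$\ind(\alpha)$.

\section{Zero-cycles and the Grothendieck group}
\label{section:k-theory}

In this section $\kk$ is arbitrary and $X$ is a smooth projective geometrically rational threefold such that
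\begin{equation}
\label{eq:pic}
\tag{P}
\Pic(X) = \Pic(X_\bkk).
\end{equation}
These assumptions are preserved by all extensions of the base field.

\subsection{The comparison sequence}

Since $\CH_0(X_\bkk) = \ZZ$, the class $\mathrm{pt} := [\cO_x] \in \rK_0(X_\bkk)$ does not depend on the point $x \in X(\bkk)$.
In particular, it is Galois-invariant.
It has infinite order because $\chi(\cO_x) = 1$.
We set
\begin{equation*}
\rP_n(X) := \{ \kappa \in \rK_0(X) \mid \kappa_\bkk = n \cdot \mathrm{pt} \},
\qquad
\rP(X) := \bigsqcup\nolimits_{n \in \ZZ} \rP_n(X),
\end{equation*}
so that a zero-cycle of degree~$n$ has a class in~$\rP_n(X)$.
We also set
\begin{equation*}
\rN(X) := \Ker\Big( H^3(\kk,\QQ/\ZZ(2)) \larrow H^3(\kk(X),\QQ/\ZZ(2)) \Big).
\end{equation*}

\begin{theorem}
\label{theorem:comparison}
There is an exact sequence
\begin{equation*}
0 \larrow \CH_0(X) \larrow \rP(X) \larrow \rN(X) \larrow 0,
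\end{equation*}
compatible with extensions of the base field.
\end{theorem}

We prove it in~\S\ref{subsection:filtration}, after a computation with the Gersten complex.

\subsection{Galois descent}

Consider the complex
\begin{equation*}
C^0 := \rK_2(\kk(X))/\Ima(\rK_2(\kk))
\larrow C^1 := \bigoplus_{x \in X^{(1)}} \kk(x)^\times
\larrow C^2 := \bigoplus_{x \in X^{(2)}} \ZZ,
\end{equation*}
where $X^{(i)}$ is the set of points of codimension~$i$.
Its cohomology groups in degrees~1 and~2 are $H^1(X,\cK_2)$ and~$\CH^2(X)$.
Let $Z \subset C^1$ be the kernel of the second arrow.
We denote by~$\bar{C}^i$ and~$\bar{Z}$ the same groups for~$X_\bkk$.

The main input is the following result of Kahn, which extends a theorem of Suslin~\cite{Suslin87}.

\begin{theorem}[{\cite[Th\'eor\`eme~3.1, Corollaire~3.2]{Kahn93}}]
\label{theorem:kahn}
The map $C^0 \to (\bar{C}^0)^\Gal$ is an isomorphism,
and there is a natural isomorphism $H^1(\Gal,\bar{C}^0) \cong \rN(X)$.
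\end{theorem}

The argument in the next lemma is that of~\cite{Bloch81} and~\cite[\S3]{CTR85}.

\begin{lemma}
\label{lemma:descent}
\leavevmode
\begin{enumerate}
\item
\label{descent:h1}
The product map $\Pic(X) \otimes \kk^\times \to H^1(X,\cK_2)$ is surjective.
\item
\label{descent:ch2}
There is an isomorphism $\Ker(\CH^2(X) \to \CH^2(X_\bkk)) \cong \rN(X)$, compatible with extensions of the base field.
\end{enumerate}
\end{lemma}

\begin{proof}
First, the natural maps
\begin{equation*}
\rK_2(\bkk) \larrow H^0(X_\bkk,\cK_2)
\qquad\text{and}\qquad
\Pic(X_\bkk) \otimes \bkk^\times \larrow H^1(X_\bkk,\cK_2)
\end{equation*}
are isomorphisms.
Indeed, this is true for~$\PP^3$.
A blowup with a smooth connected center does not change the first map and adds a summand~$\bkk^\times$ to both sides of the second.
So the claim follows from weak factorization~\cite{AKMW}.

By~\eqref{eq:pic} there are divisors $D_1,\dots,D_m$ on~$X$ whose classes form a basis of~$\Pic(X_\bkk)$.
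Constant functions on them define a $\Gal$-equivariant map $(\bkk^\times)^m \to \bar{Z}$.
By the above we obtain an isomorphism of Galois modules
\begin{equation}
\label{eq:splitting}
\bar{Z} \cong \bar{C}^0 \oplus (\bkk^\times)^m.
\end{equation}
Since $(\bar{C}^i)^\Gal = C^i$ for $i \in \{1,2\}$, we have $\bar{Z}^\Gal = Z$.
Taking invariants in~\eqref{eq:splitting} and using Theorem~\ref{theorem:kahn}, we get $Z \cong C^0 \oplus (\kk^\times)^m$.
This proves~\ref{descent:h1}.

The group $\bar{C}^1/\bar{Z} \subset \bar{C}^2$ consists of the cycles rationally equivalent to zero on~$X_\bkk$.
Therefore, the kernel in~\ref{descent:ch2} is the cokernel of the map $C^1 \to (\bar{C}^1/\bar{Z})^\Gal$.
By Shapiro's lemma and Hilbert's Theorem~90 we have $H^1(\Gal,\bar{C}^1) = 0$, so this cokernel is $H^1(\Gal,\bar{Z})$.
By~\eqref{eq:splitting} and Hilbert's Theorem~90 the embedding $\bar{C}^0 \subset \bar{Z}$
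induces an isomorphism $H^1(\Gal,\bar{C}^0) \cong H^1(\Gal,\bar{Z})$, and Theorem~\ref{theorem:kahn} applies.
None of these isomorphisms depends on the choice of the~$D_i$, and all of them commute with field extensions.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem:comparison}}
\label{subsection:filtration}

Let $F^i \subset \rK_0(X)$ be the subgroup generated by the sheaves supported in codimension at least~$i$.
Recall that $F^0/F^1 \cong \ZZ$ by the rank and $F^1/F^2 \cong \Pic(X)$ by the determinant.

\begin{lemma}
\label{lemma:filtration}
The natural maps $\CH^2(X) \to F^2/F^3$ and $\CH_0(X) \to F^3$ are isomorphisms.
\end{lemma}

\begin{proof}
We use the Brown--Gersten--Quillen spectral sequence~\cite[\S7]{Quillen}
\begin{equation*}
E_2^{p,q} = H^p(X,\cK_{-q}) \Longrightarrow \rK_{-p-q}(X).
\end{equation*}
Here $E_2^{p,-p} = \CH^p(X)$ and $E_\infty^{p,-p} = F^p/F^{p+1}$, and the differentials starting at these terms are zero.
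For $p \le 3$ the differentials that arrive at them start at subquotients of
\begin{equation*}
E_2^{0,-1} = \kk^\times
\qquad\text{and}\qquad
E_2^{1,-2} = H^1(X,\cK_2).
\end{equation*}
Elements of the first group come from~$\rK_1(X)$.
By Lemma~\ref{lemma:descent}\ref{descent:h1} the second group is generated by constants $c \in \kk^\times$ on prime divisors~$D$.
Such an element comes from the automorphism~$c$ of the sheaf~$\cO_D$,
i.e., from~$\rK_1$ of the category of sheaves supported in codimension at least~1.
Thus, both groups consist of permanent cycles, and the differentials in question vanish.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{theorem:comparison}}]
A class $\kappa \in \rP(X)$ has rank~0.
Its determinant is trivial because $\Pic(X) \to \Pic(X_\bkk)$ is injective.
Hence $\kappa \in F^2$.
Over~$\bkk$ the group~$F^3$ is generated by~$\mathrm{pt}$.
Therefore, $\rP(X)$ is the preimage in~$F^2$ of the kernel of the extension of scalars on~$F^2/F^3$.
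It remains to apply Lemma~\ref{lemma:filtration} to~$X$ and~$X_\bkk$, and then Lemma~\ref{lemma:descent}\ref{descent:ch2}.
\end{proof}

\section{Twisted curves over number fields}
\label{section:curves}

The purpose of this section is to prove the following local-global principle.

\begin{theorem}
\label{theorem:curves}
Let $\Gamma$ be a curve over a number field~$\kk$, let $\alpha \in \Br(\Gamma)$, and let $\delta \in \Pic(\Gamma_\bkk)^\Gal$.
The map
\begin{equation*}
\Pic_\delta(\Gamma,\alpha) \larrow \prod\nolimits_v \Pic_\delta(\Gamma_v,\alpha)
\end{equation*}
is surjective.
If $\ind(\alpha)$ is squarefree, it is bijective.
\end{theorem}

\subsection{Determinants}

We begin with a geometric lemma.

\begin{lemma}
\label{lemma:det}
Let $\cV$ and $\cW$ be vector bundles of the same rank $n \ge 1$ on a curve~$\Gamma$ over an algebraically closed field.
For a line bundle~$\cL$ set $\cM := \det(\cV)^\vee \otimes \det(\cW \otimes \cL)$.
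If $\deg(\cL)$ is sufficiently large, the differential of the map
\begin{equation*}
\det \colon \Hom(\cV,\cW \otimes \cL) \larrow H^0(\Gamma,\cM)
\end{equation*}
is surjective at some point.
\end{lemma}

\begin{proof}
We may assume $n \ge 2$.
Let $\mathfrak{sl}(\cV)$ be the bundle of traceless endomorphisms and set $\Theta := H^0(\Gamma,\mathfrak{sl}(\cV) \otimes \omega_\Gamma)$.
The value of a nonzero $\theta \in \Theta$ at a general point~$y$ is not a scalar, so it fails to preserve some line in the fiber~$\cV_y$.
Since $\Theta$ is finite-dimensional, we can find distinct points $y_1,\dots,y_m$ and lines $\ell_j \subset \cV_{y_j}$
such that no nonzero $\theta \in \Theta$ preserves all the~$\ell_j$.

Let $\cR_0$ be the sheaf of traceless meromorphic endomorphisms of~$\cV$ that are regular away from the~$y_j$
and have at~$y_j$ at most a simple pole whose leading coefficient has image in~$\ell_j$.
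These leading coefficients form the space $\Hom(\cV_{y_j}/\ell_j,\ell_j)$.
Its orthogonal with respect to the trace form is the stabilizer of~$\ell_j$.
So, by Serre duality,
\begin{equation}
\label{eq:h1}
H^1(\Gamma,\cR_0)^\vee \cong \{ \theta \in \Theta \mid \text{$\theta(y_j)$ preserves $\ell_j$ for all $j$} \} = 0.
\end{equation}

Set $\cH := \cV^\vee \otimes \cW \otimes \cL$.
If $\deg(\cL)$ is large, the evaluation map
\begin{equation*}
H^0(\Gamma,\cH) \larrow \cH_{y_1} \oplus \dots \oplus \cH_{y_m} \oplus \cH_y
\end{equation*}
is surjective for every $y \notin \{y_1,\dots,y_m\}$.
Fix elements $\varphi_j \in \cH_{y_j}$ with kernel~$\ell_j$,
and let~$\varphi$ be a general section of~$\cH$ such that $\varphi(y_j) = \varphi_j$ for all~$j$.
Then $\varphi$ is generically an isomorphism.
Matrices of corank at least~2 have codimension~4, so~$\varphi$ has corank at most~1 at every point.
Hence its adjugate~$\adj(\varphi)$ vanishes nowhere, and the morphism of sheaves
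\begin{equation*}
\tau \colon \cH \larrow \cM,
\qquad
\psi \longmapsto \tr(\adj(\varphi) \circ \psi),
\end{equation*}
is surjective.
On global sections~$\tau$ induces the differential of~$\det$ at~$\varphi$.
It is therefore enough to show that $H^1(\Gamma,\cR) = 0$, where $\cR := \Ker(\tau)$.

If $a$ is a local section of~$\cR_0$, then $\varphi \circ a$ is regular because $\varphi(y_j)$ kills~$\ell_j$.
Moreover, $\tau(\varphi \circ a) = \det(\varphi)\tr(a) = 0$.
This gives an embedding $\cR_0 \hookrightarrow \cR$.
Both sheaves have rank~$n^2 - 1$, so the cokernel is torsion, and the required vanishing follows from~\eqref{eq:h1}.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem:curves}}

Set $r := \ind(\alpha)$.
Let $S$ be the set of places~$v$ such that $\alpha$ is nonzero in~$\Br(\Gamma_v)$.
It is finite by Theorem~\ref{theorem:arithmetic}\ref{ar:good}.
For $v \notin S$ we have $\Pic(\Gamma_v,\alpha) = \Pic(\Gamma_v)$, so $\Pic_\delta(\Gamma_v,\alpha)$ has at most one element.

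\begin{lemma}
\label{lemma:div-local}
A divisor~$E$ on~$\Gamma$ lies in $\Div(\Gamma,\alpha)$ if its pullback lies in $\Div(\Gamma_v,\alpha)$ for all $v \in S$.
\end{lemma}

\begin{proof}
The same condition holds trivially for $v \notin S$.
Let $y$ be a closed point of multiplicity~$m_y$ in~$E$.
The points of~$\Gamma_v$ over~$y$ correspond to the places~$w$ of~$\kk(y)$ over~$v$.
They have residue fields~$\kk(y)_w$ and multiplicity~$m_y$.
So every local index of~$\alpha(y)$ divides~$m_y$, and we conclude by Theorem~\ref{theorem:arithmetic}\ref{ar:br}.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{theorem:curves}}]
First, we prove surjectivity.
Let $\xi_v \in \Pic_\delta(\Gamma_v,\alpha)$ be given for all~$v$.
Then the class $\partial(\delta) \in \Br(\kk)$ from~\eqref{eq:hs} is locally trivial, hence trivial.
So $\delta$ is the class of a divisor~$D$ on~$\Gamma$.

For $v \in S$ we use Lemma~\ref{lemma:k0-curve} to write
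\begin{equation*}
\xi_v = [\cW_v] - [\cV_v],
\end{equation*}
where $\cV_v$ and $\cW_v$ are twisted vector bundles of equal rank on~$\Gamma_v$.
This rank is a multiple of the index of~$\alpha$ on~$\Gamma_v$, which divides~$r$.
Adding to both bundles several copies of a twisted bundle of minimal rank,
we may assume that for all $v \in S$ the rank is the same positive multiple~$n$ of~$r$.

Let $B$ be an effective divisor of large degree on~$\Gamma$.
Note that $nB \in \Div(\Gamma,\alpha)$ and that $[\cW_v(B)] - [\cW_v]$ is the class of~$nB$.
The line bundle $\cM_v := \det(\cV_v)^\vee \otimes \det(\cW_v(B))$ is untwisted.
If $\varphi \colon \cV_v \to \cW_v(B)$ is a morphism with $\det(\varphi) \ne 0$,
its cokernel is a torsion sheaf with divisor $\ddiv(\det(\varphi))$.
Therefore,
\begin{equation}
\label{eq:det-class}
\ddiv(\det(\varphi)) \in \Div(\Gamma_v,\alpha),
\qquad
[\ddiv(\det(\varphi))] = \xi_v + [nB] \quad\text{in $\Pic(\Gamma_v,\alpha)$}.
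\end{equation}

Over the algebraic closure of~$\kk_v$ the class~$\alpha$ is trivial, so Lemma~\ref{lemma:det} applies to the map
\begin{equation*}
\det \colon \Hom(\cV_v,\cW_v(B)) \larrow H^0(\Gamma_v,\cM_v).
\end{equation*}
Its differential is surjective on a nonempty Zariski open subset of the source, hence at some $\kk_v$-point.
By the implicit function theorem the image of the $\kk_v$-points
contains a nonempty $v$-adically open set $\Omega_v \subset H^0(\Gamma_v,\cM_v) \setminus \{0\}$.
By~\eqref{eq:det-class} the geometric class of~$\cM_v$ is $\delta + [nB]$,
so we can identify~$\cM_v$ with the pullback of $\cO_\Gamma(D + nB)$.

By weak approximation there is a nonzero section $s \in H^0(\Gamma,\cO_\Gamma(D + nB))$ that lies in~$\Omega_v$ for every $v \in S$.
By~\eqref{eq:det-class} and Lemma~\ref{lemma:div-local} we have $\ddiv(s) \in \Div(\Gamma,\alpha)$.
Consider the element
\begin{equation*}
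\xi := [\ddiv(s) - nB] \in \Pic_\delta(\Gamma,\alpha).
\end{equation*}
Its localization at~$v$ is~$\xi_v$.
For $v \in S$ this is~\eqref{eq:det-class}, and for $v \notin S$ there is no other element in~$\Pic_\delta(\Gamma_v,\alpha)$.
This proves surjectivity.

Now assume that~$r$ is squarefree.
Injectivity follows in the usual way from the theorems of Kato and Merkurjev--Suslin.
Two elements of $\Pic_\delta(\Gamma,\alpha)$ differ by the class of~$\ddiv(f)$ for some $f \in \kk(\Gamma)^\times$.
If they have the same localizations, then for every $v \in S$
\begin{equation*}
f = c_v \Nrd(a_v),
\qquad
c_v \in \kk_v^\times,
\quad
a_v \in (A \otimes \kk_v(\Gamma))^\times.
\end{equation*}
Choose $c \in \kk^\times$ such that $c/c_v$ is an $r$-th power in~$\kk_v$ for all $v \in S$.
Then $f/c$ is a reduced norm over~$\kk_v(\Gamma)$ for $v \in S$.
The same holds for $v \notin S$, where the algebra is split.
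So the class $(f/c) \cup [A] \in H^3(\kk(\Gamma),\mu_r^{\otimes 2})$ vanishes over every field~$\kk_v(\Gamma)$,
and it is zero by Theorem~\ref{theorem:arithmetic}\ref{ar:kato}.
By Theorem~\ref{theorem:ms} the function~$f/c$ is a reduced norm from~$A$.
Thus, $\ddiv(f) = \ddiv(f/c)$ is trivial in~$\Pic(\Gamma,\alpha)$.
\end{proof}

\section{A local-global principle for threefolds}
\label{section:general}

\subsection{The statement}

We combine the results of the two previous sections as follows.

\begin{theorem}
\label{theorem:general}
Let $X$ be a smooth projective geometrically rational threefold over a number field~$\kk$.
Assume that~\eqref{eq:pic} holds, together with the following two conditions.
\begin{itemize}
\item[(S)]
There is a semiorthogonal decomposition
\begin{equation*}
\Db(X) = \langle \Db(Y_1,\alpha_1), \dots, \Db(Y_m,\alpha_m) \rangle
\end{equation*}
given by Fourier--Mukai functors over~$\kk$, where each~$Y_i$ is either $\Spec(\kk)$ or a curve, and $\alpha_i \in \Br(Y_i)$.
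\item[(I)]
If $Y_i$ is a curve, then $\ind(\alpha_i)$ is squarefree.
\end{itemize}
Then all the assertions of Theorem~\textup{\ref{theorem:main}} hold for~$X$.
\end{theorem}

Full faithfulness, semiorthogonality, and generation can be expressed in terms of the Fourier--Mukai kernels,
so the decomposition in~(S) persists over any field extension~$F/\kk$, cf.~\cite{K11}.
It gives isomorphisms
\begin{equation}
\label{eq:k0-sum}
\rK_0(X_F) \cong \bigoplus\nolimits_i \rK_0((Y_i)_F,\alpha_i),
\end{equation}
functorial in~$F$.
We denote by $\pi_i \in \rK_0((Y_i)_\bkk,\alpha_i)$ the components of the class~$\mathrm{pt}$.
They are Galois-invariant.
By~\eqref{eq:k0-sum} the set $\rP_n(X_F)$ is the product of the sets
\begin{equation*}
\rP_{n,i}(F) := \{ \kappa \in \rK_0((Y_i)_F,\alpha_i) \mid \kappa_{\bar{F}} = n \cdot (\pi_i)_{\bar{F}} \}.
\end{equation*}

\subsection{The class of a point}

We first check that the rank causes no obstruction on the curves.

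\begin{lemma}
\label{lemma:rank}
In the situation of Theorem~\textup{\ref{theorem:general}} assume that $Y_i = \Gamma$ is a curve.
Then $\ind(\alpha_i)$ divides $\rk(\pi_i)$.
\end{lemma}

\begin{proof}
Over the field $F = \kk(X)$ the threefold has a point, so $\rP_{1,i}(F) \ne \varnothing$.
Thus, there is a twisted class of rank~$\rk(\pi_i)$ on~$\Gamma_F$,
and so $\rk(\pi_i) \cdot \alpha_i$ vanishes in the Brauer group of the field $F(\Gamma) = \kk(\Gamma)(X)$.
By~\eqref{eq:pic} and the sequence~\eqref{eq:hs} for~$X_{\kk(\Gamma)}$,
the map $\Br(\kk(\Gamma)) \to \Br(\kk(\Gamma)(X))$ is injective.
Hence the period of~$\alpha_i$ divides~$\rk(\pi_i)$.
By~(I) the period is equal to the index.
\end{proof}

\begin{proposition}
\label{proposition:pn}
In the situation of Theorem~\textup{\ref{theorem:general}} the map
\begin{equation*}
\rP_n(X) \larrow \prod\nolimits_v \rP_n(X_v)
\end{equation*}
is bijective for every $n \in \ZZ$.
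Moreover, the groups $\rP_0(X_v)$ have finite exponent and vanish for almost all~$v$.
\end{proposition}

\begin{proof}
It is enough to prove the same assertions for each of the sets~$\rP_{n,i}$.

First, assume $Y_i = \Spec(\kk)$.
By~\eqref{eq:k0-point} the set $\rP_{n,i}(F)$ has one element if the index of~$\alpha_i$ over~$F$ divides $n \cdot \rk(\pi_i)$,
and is empty otherwise.
So Theorem~\ref{theorem:arithmetic}\ref{ar:br} applies.

Next, assume that $Y_i = \Gamma$ is a curve.
By Lemma~\ref{lemma:rank} there is a class $\kappa_0 \in \rK_0(\Gamma,\alpha_i)$ of rank~$\rk(\pi_i)$.
The difference $\pi_i - (\kappa_0)_\bkk$ has rank~0, so it is an element $\delta \in \Pic(\Gamma_\bkk)^\Gal$.
By Lemma~\ref{lemma:k0-curve} subtraction of~$n\kappa_0$ gives bijections
\begin{equation*}
\rP_{n,i}(F) \cong \Pic_{n\delta}(\Gamma_F,\alpha_i),
\end{equation*}
functorial in~$F$.
The first assertion now follows from~(I) and Theorem~\ref{theorem:curves}.
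Finally, the group $\Pic_0(\Gamma_v,\alpha_i)$ is killed by~$\ind(\alpha_i)$,
and it vanishes for almost all~$v$ by Theorem~\ref{theorem:arithmetic}\ref{ar:good}.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem:general}}

We prove the three assertions in turn.

\begin{proof}[Proof of~\ref{main:ch0}]
By Theorem~\ref{theorem:comparison} the group $\CH_0(X)$ embeds into~$\rP(X)$,
so injectivity follows from Proposition~\ref{proposition:pn}.

Let $z_v \in \CH_0(X_v)$ be classes of the same degree~$n$.
By Proposition~\ref{proposition:pn} there is a class $\kappa \in \rP_n(X)$ whose localization at each~$v$ is the image of~$z_v$.
Consider the image of~$\kappa$ in $\rN(X) \subset H^3(\kk,\QQ/\ZZ(2))$.
It vanishes over every~$\kk_v$, because there~$\kappa$ comes from a zero-cycle.
So it is zero by Theorem~\ref{theorem:arithmetic}\ref{ar:h3}.
By Theorem~\ref{theorem:comparison} the class~$\kappa$ comes from some $z \in \CH_0(X)$.
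Since $\CH_0(X_v)$ embeds into~$\rP(X_v)$, the localization of~$z$ at~$v$ is~$z_v$.
\end{proof}

\begin{proof}[Proof of~\ref{main:index}]
The group $\rA_0(X_v)$ embeds into~$\rP_0(X_v)$, so it has finite exponent and vanishes for almost all~$v$.
Hence the first claim is the case $n = 0$ of~\ref{main:ch0}.
Furthermore, every~$I(X_v)$ divides~$I(X)$.
Conversely, if~$n$ is the least common multiple of the~$I(X_v)$, then every~$X_v$ has a zero-cycle of degree~$n$,
and by~\ref{main:ch0} so does~$X$.
\end{proof}

\begin{proof}[Proof of~\ref{main:e}]
The sequence~\eqref{eq:e} is a complex by the reciprocity law.
Its middle term is $\prod_v M_v^\wedge$.
For finite~$v$ the group $\rA_0(X_v)$ has finite exponent, so there is an exact sequence
\begin{equation*}
0 \larrow \rA_0(X_v) \larrow M_v^\wedge \xrightarrow{\ \deg\ } I(X_v) \cdot \ZZ^\wedge \larrow 0.
\end{equation*}
For real~$v$ the group $M_v = M_v^\wedge$ is the quotient of~$\CH_0(X_v)$ by a single class of degree~2,
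so the degree is defined on it modulo~2.
For complex~$v$ we have $M_v = 0$.

Let $(z_v)$ be an element of the middle term orthogonal to~$\Br(X)$ and set $d_v := \deg(z_v)$.
Pairing it with constant classes, we get
\begin{equation*}
\sum\nolimits_v d_v \cdot \inv_v(a) = 0
\qquad\text{for all $a \in \Br(\kk)$}.
\end{equation*}
We apply this to classes~$a$ with exactly two nonzero local invariants.
It follows that the~$d_v$ for finite~$v$ are all equal to one element $d \in \ZZ^\wedge$,
and that $d_v \equiv d \bmod 2$ for real~$v$.
If~$v$ is real and $I(X_v) = 2$, then $d_v = 0$, so~$d$ is even.
Thus, $d$ is divisible by every~$I(X_v)$, and by~\ref{main:index} it is divisible by~$I(X)$.

Let $z$ be a zero-cycle of degree~$I(X)$ on~$X$.
After subtracting the image of the element $(d/I(X)) \cdot z \in \CH_0(X)^\wedge$ we may assume $d = 0$.
Then each~$z_v$ comes from~$\rA_0(X_v)$, and by~\ref{main:ch0} the family~$(z_v)$ comes from~$\rA_0(X)$.
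\end{proof}

\section{Prime Fano threefolds}
\label{section:fano}

In this section $X$ is a prime Fano threefold of genus $g \in \{7,9,10,12\}$ over a field~$\kk$.
It is geometrically rational, see~\cite[\S1.1]{KP}.
It satisfies~\eqref{eq:pic} because the generator $H := -K_X$ of~$\Pic(X_\bkk)$ is defined over~$\kk$.

\subsection{Semiorthogonal decompositions}

Condition~(S) is provided by the following result of Kuznetsov.
In part~\ref{sod:curve} we have moved the curve component to the left by a mutation.

\begin{theorem}[{\cite[Theorems~1.1 and~1.3, \S5]{K22}}]
\label{theorem:sod}
The category $\Db(X)$ has the following semiorthogonal decomposition, given by Fourier--Mukai functors over~$\kk$.
\begin{enumerate}
\item
If $g = 12$, it has four components of the form $\Db(\Spec(\kk),\beta_i)$ with $\beta_i \in \Br(\kk)$.
\item
\label{sod:curve}
If $g \in \{7,9,10\}$, the Mukai bundle~$\cU$ is defined over~$\kk$ and
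\begin{equation}
\label{eq:sod}
\Db(X) = \langle \Phi(\Db(\Gamma,\alpha)), \cO, \cU^\vee \rangle,
\end{equation}
where $\Gamma$ is a curve and $\alpha \in \Br(\Gamma)$ is killed by the integer~$r$ from the table below.
\end{enumerate}
\end{theorem}

\begin{equation*}
\begin{array}{c|cccc}
& g & \rk(\cU) & g(\Gamma) & r \\
\hline
X_{12} & 7 & 5 & 7 & 1 \\
X_{16} & 9 & 3 & 3 & 2 \\
X_{18} & 10 & 2 & 2 & 3
\end{array}
\end{equation*}

\subsection{The index of the Brauer class}

Theorem~\ref{theorem:sod} bounds the period of~$\alpha$, while condition~(I) concerns the index.
To bound the latter we use the description of the curve component over~$\bkk$
given in~\cite[\S\S6.3--6.4]{K06} and~\cite[\S\S9.1--9.2]{KP}.
For $g \in \{9,10\}$ the category $\langle \cO,\cU^\vee \rangle^\perp \subset \Db(X_\bkk)$
is equivalent to the derived category of a curve in such a way that the structure sheaves of points
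correspond to vector bundles~$\cE_y$ of rank~$r$ which fit into exact sequences
\begin{equation}
\label{eq:ey}
0 \larrow \cE_y \larrow \cO^{\oplus 6} \larrow (\cU^\vee)^{\oplus r} \larrow \cE_y(H) \larrow 0.
\end{equation}

\begin{proposition}
\label{proposition:index}
If $g \in \{7,9,10\}$, then $\ind(\alpha)$ divides~$6$.
In particular, it is squarefree.
\end{proposition}

\begin{proof}
For $g = 7$ we have $\alpha = 0$, so assume $g \in \{9,10\}$.
An equivalence between derived categories of curves of genus at least~2
takes structure sheaves of points to shifts of such sheaves, see~\cite{BO01}.
So for a point of~$\Gamma_\bkk$ the image under~$\Phi$ of its structure sheaf~$\cO_y$ is a shift of one of the above bundles,
which we denote by~$\cE_y$.

Let $\Phi^!$ be the right adjoint functor of~$\Phi$.
The object $\Phi^!(\cO) \in \Db(\Gamma,\alpha)$ is defined over~$\kk$, so its rank is divisible by~$\ind(\alpha)$.
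We compute this rank over~$\bkk$:
\begin{equation*}
\rk(\Phi^!(\cO)) = -\chi(\cO_y,\Phi^!(\cO)) = -\chi(\Phi(\cO_y),\cO) = \pm\chi(\cE_y,\cO).
\end{equation*}
From~\eqref{eq:ey} we obtain
\begin{equation*}
\chi(\cE_y,\cO) = 6\chi(\cO,\cO) - r\chi(\cU^\vee,\cO) + \chi(\cE_y(H),\cO).
\end{equation*}
The second term vanishes by semiorthogonality of~\eqref{eq:sod}.
The third term is equal to $-\chi(\cO,\cE_y)$ by Serre duality, so it vanishes for the same reason.
Thus, $\chi(\cE_y,\cO) = 6$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{theorem:main}}]
Condition~\eqref{eq:pic} was checked at the beginning of this section.
Condition~(S) holds by Theorem~\ref{theorem:sod}.
Condition~(I) is empty for $g = 12$, and holds by Proposition~\ref{proposition:index} in the other cases.
So Theorem~\ref{theorem:general} applies.
\end{proof}

\begin{remark}
\label{remark:v4}
A smooth intersection of two quadrics in~$\PP^5$ also satisfies~\eqref{eq:pic} and~(S),
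with a twisted curve of genus~2, see~\cite[Theorem~1.3]{K22}.
In this case the curve component of the class of a point has rank~$\pm 2$,
while the computation above only shows that $\ind(\alpha)$ divides~4.
So Theorem~\ref{theorem:general} applies if $\ind(\alpha) \le 2$, and says nothing if $\ind(\alpha) = 4$.
For the relation between local-global principles for zero-cycles and period-index problems see~\cite{LPS14}.
\end{remark}

\subsection{Fano threefolds of genus~7}

In genus~7 the group of zero-cycles can be determined over any field.

\begin{proposition}
\label{proposition:genus-7}
Let $X$ be a prime Fano threefold of genus~$7$ over a field~$\kk$ of characteristic zero.
Then $\rA_0(X) = 0$, $I(X) \in \{1,2\}$, and $\rN(X) \cong \ZZ/I(X)$.
In particular, $X$ has a zero-cycle of degree~$1$ if $H^3(\kk,\QQ/\ZZ(2)) = 0$.
\end{proposition}

\begin{proof}
By~\eqref{eq:sod} we have $\rK_0(X_F) \cong \Pic(\Gamma_F) \oplus \ZZ^3$, functorially in~$F$.
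So each set~$\rP_n(X)$ has at most one element.
Let $\delta \in \Pic(\Gamma_\bkk)^\Gal$ be the first component of the class~$\mathrm{pt}$.
Since~$X$ has a point over~$\kk(X)$, the class $\partial(\delta) \in \Br(\kk)$ vanishes in~$\Br(\kk(X))$.
By~\eqref{eq:pic} and~\eqref{eq:hs} it is zero.
Thus, $\delta \in \Pic(\Gamma)$ and $\rP_1(X) \ne \varnothing$.

It follows that $\rP(X) \cong \ZZ$, and the sequence of Theorem~\ref{theorem:comparison} takes the form
\begin{equation*}
0 \larrow \CH_0(X) \xrightarrow{\ \deg\ } \ZZ \larrow \rN(X) \larrow 0.
\end{equation*}
Finally, $I(X)$ divides both $H^3 = 12$ and $\deg(\mathrm{c}_3(X)) = 4 - 2g(\Gamma) = -10$.
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{corollary:main}}]
By Proposition~\ref{proposition:genus-7} and Theorem~\ref{theorem:arithmetic}\ref{ar:h3}
we have $I(X_v) = 1$ for every non-real place~$v$.
For a real place we have $I(X_v) = 1$ if and only if $X(\kk_v) \ne \varnothing$.
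So the first two conditions are equivalent by Theorem~\ref{theorem:main}\ref{main:index}.

Since $I(X)$ divides~2, the second condition means that~$X$ has a point over an extension of odd degree.
By~\cite[Theorem~1.1(ii)]{KP} a prime Fano threefold of genus~7 over a field of characteristic zero
is rational exactly when it has a point.
Hence the last two conditions are equivalent as well.
\end{proof}

\end{document}
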